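# The Galois action on the stable homotopy type of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moduli spaces of polarized abelian varieties with prescribed endomorphisms stabilize to a symplectic $K$-theory spectrum, on which $\mathrm{Aut}(\mathbb C)$ acts. We determine this action after $K(1)$-localization at any odd prime $p$, for every semisimple algebra with positive involution and every level prime to $p$. The spectrum is dual to the minus part of a relative algebraic $K$-theory spectrum, on which the action is evident.

The proof does not use complex multiplication. It rests on Atiyah duality for abelian schemes, which identifies the Thom spectrum of the Lie algebra with a sphere built from the Tate module.

## 1. Introduction

### 1.1. Motivation and results

The $p$-adic homology of $\mathrm{Sp}_{2g}(\mathbb Z)$ is the étale homology of $\mathcal A_g$, and so it is a Galois module. In the stable range it is governed by a spectrum $\mathrm{KSp}(\mathbb Z)$. Feng, Galatius and Venkatesh [FGV] computed the Galois action on the homotopy groups of this spectrum at odd primes. In degree $4k-2$ they found the universal extension of $\mathbb Z_p(2k-1)$ by a trivial module. Their proof generates these groups by classes coming from CM abelian varieties, and then applies the main theorem of complex multiplication.

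Two problems remain. First, the action on stable homology depends on the action on the spectrum itself, and the last remark of [FGV, §7] asks for a description at that level. Second, $\mathcal A_g$ is only one of the families of Shimura varieties that stabilize: there is one for each algebra with positive involution. We treat both problems by a single formula.

Let $B$ be a finite-dimensional semisimple $\mathbb Q$-algebra with a positive involution $*$, and let $R\subset B$ be a $*$-stable hereditary order. Every $(B,*)$ contains such an order [Sch74]. Let $\mathcal A_R$ be the stack over $\mathbb Q$ of principally polarized abelian schemes with an action of $R$ on which the Rosati involution is $*$. Its components are PEL Shimura varieties, for example Siegel, Hilbert–Siegel, unitary or quaternionic ones.

Group completion with respect to the product of abelian varieties gives a spectrum $\mathrm{KSp}(R)$. The homology of $\Omega^\infty_0\mathrm{KSp}(R)$ is the stable homology of these Shimura varieties, and $G=\mathrm{Aut}(\mathbb C)$ acts on the $p$-completion of the spectrum (§4.2).

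#### 1.1.1. Statement of main results

Fix an odd prime $p$. We write $\mathbf K$ and $\mathbf{KSp}$ for the $K(1)$-localizations of $K$ and $\mathrm{KSp}$, and $X^\vee$ for the $p$-adic Anderson dual. Dualization of modules splits each $K$-theory spectrum into eigenspectra $\mathbf K^\pm$.

For $N$ prime to $p$, the $N$-torsion of an abelian scheme defines an equivariant map to $\mathbf K(R/N)$, where $G$ acts trivially on the target. We define the spectrum of level $N$ by
$$\mathbf{KSp}(R,N)=\mathrm{fib}\big(\mathbf{KSp}(R)\to \mathbf K(R/N)^+\big).$$
Let $R^\circ$ be the opposite ring, and consider the relative $K$-theory spectrum
$$\mathbf Y_{\mathbb C}(R^\circ[\tfrac1N])=\mathrm{cofib}\Big(\mathbf K(R^\circ[\tfrac1N])\longrightarrow \mathbf K(R^\circ\otimes\mathbb Z_p)\oplus\mathbf K(R^\circ\otimes\mathbb C)\Big).$$
The group $G$ acts on it through its action on the ring $\mathbb C$.

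> **Main theorem** (see Theorem 6.1). For every odd prime $p$ and every $N$ prime to $p$, there is an equivalence of spectra with $\mathrm{Aut}(\mathbb C)$-action
> $$\mathbf{KSp}(R,N)\;\simeq\;\big(\mathbf Y_{\mathbb C}(R^\circ[\tfrac1N])^-\big)^\vee .$$

No abelian varieties appear on the right. The theorem is new already for $R=\mathbb Z$ and $N=1$, where it identifies $\mathbf{KSp}(\mathbb Z)$ with the dual of the minus part of the relative $K$-theory of $\mathbb Z\to\mathbb Z_p\times\mathbb C$.

The equivalence comes from a reciprocity law that holds for every abelian scheme. A lisse $\mathbb Z_p$-sheaf $T$ determines a family of $p$-adic spheres $J(T)$, the stable top cell of its classifying space. A vector bundle $\mathcal V$ determines another such family, its étale Thom spectrum $\mathrm{Th}(\mathcal V)$.

> **Theorem** (see Theorem 5.3). Let $p$ be any prime. For abelian schemes $A$ over $\mathbb Z[1/p]$-schemes, the classes of $J(T_pA)$ and $\mathrm{Th}(\mathrm{Lie}\,A)$ in the $p$-completed Picard spectrum are homotopic. The homotopy is natural in the base and coherently compatible with products.

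#### 1.1.2. Consequences

In §7 we deduce the following.

- There is an explicit cocycle for the action on every homotopy group (Theorem 7.1). For $R=\mathbb Z$ it gives the universal extensions of [FGV], now at every level prime to $p$. For a CM field, in degree zero, it is Tate's half-transfer.
- The Hodge map has a section, on the level of spectra, that is equivariant for a decomposition group at $p$ (Proposition 7.4).
- Suppose $p$ is prime to the Schur indices of $B$. Then the theorem determines the action on stable homology in all degrees. Over an explicit cyclotomic tower this action factors through an abelian extension in which the primes above $p$ split (Corollary 7.5).

**Remark 1.1.** The main theorem does not cover $p=2$ or levels divisible by $p$. As in [FGV], $G$ is regarded as a discrete group. The norm residue theorem is used only in Corollary 7.5, to remove the localization.

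### 1.2. Method of proof and outline of paper

The $p$-adic homotopy type of an abelian variety $A$ is the classifying space of $T_pA$. Its top cell is therefore $J(T_pA)$. Since $A$ is a smooth proper group, its top cell is also $\mathrm{Th}(\mathrm{Lie}\,A)$. Both descriptions are algebraic, so their comparison commutes with Galois conjugation.

Now let $R$ act on $A$. A right module over $R\otimes\mathbb Z_p$ can be tensored with $T_pA$, and one over $R\otimes\mathbb C$ can be tensored with $\mathrm{Lie}\,A$. In either case we get a sphere. If both modules come from an $R$-module $M$, the reciprocity law for $M\otimes_RA$ identifies the two spheres. This defines an equivariant pairing between $\mathbf Y_{\mathbb C}(R^\circ)$ and $\mathbf{KSp}(R)$.

To see that the pairing is perfect we may forget the Galois action. It then splits into Poitou–Tate duality and the self-duality of complex $K$-theory.

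The sections are arranged as follows.

- §2, *Recollections on algebraic $K$-theory:* duality, descent and involutions.
- §3, *Poitou–Tate duality for hereditary orders:* we extend the theorem of Blumberg and Mandell [BM20] to $R$.
- §4, *Symplectic $K$-theory:* the underlying spectrum and the Galois action.
- §5, *Atiyah duality for abelian schemes:* the reciprocity law and its behavior under isogenies.
- §6, *The main theorem and its proof.*
- §7, *Consequences in homotopy and homology.*

**Remark 1.2.** Besides [FGV], the closest earlier work is Clausen's. The map $J$ over a point, its comparison with the real $J$-homomorphism through Atiyah duality for real tori, and the device of pairing with modules over a ring are all his [Cl11, Cl17]. They build on the dualizing spectra of Klein [Kle01], Bauer [Bau04] and Rognes [Rog08]. The Galois invariance of $\mathrm{Th}$ underlies Sullivan's proof of the Adams conjecture [Sul74]. Pan and Petrov have announced a related rational formula, over $p$-adic fields, for characteristic classes of $p$-adic local systems. What we add is the algebraic form of Clausen's comparison, and the fact that it computes the Galois action.

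### 1.3. Notation

The prime $p$ is odd except in §5.

- $c\in G$ is complex conjugation, and $B_\Lambda=B\otimes\Lambda$.
- $K(R)$ is formed from left modules, and $K(R^\circ)$ from right modules.
- $\mathbb Z_N=\prod_{\ell\mid N}\mathbb Z_\ell$ and $\mathbb Q_N=\mathbb Z_N[1/N]$.
- $\mathfrak r_N$ is the intersection of the maximal two-sided ideals of $R$ that contain $N$.
- $\mathbf K(R\text{ on }N)$ is the fibre of $\mathbf K(R)\to\mathbf K(R[1/N])$.

## 2. Recollections on algebraic $K$-theory

This section collects standard facts in the form we need.

### 2.1. Duality for $K(1)$-local spectra

Let $P$ be the $p$-completion of the Picard spectrum of the $p$-complete sphere $\mathbb S_p$. Put $\omega=L_{K(1)}P$ and $X^\vee=\mathrm{map}(X,\omega)$. We use two facts from [Cl17, §1.2].

**(D1)** The $\mathbb Z_p$-module $\pi_0\omega$ is free on $[S^1]$. A unit $u\in\mathbb Z_p^\times$ gives a class $[u]\in\pi_1\omega$. For $\varphi\in\pi_{-1}L_{K(1)}\mathbb S=\mathrm{Hom}(\mathbb Z_p^\times,\mathbb Z_p)$ one has $[u]\varphi=2\varphi(u)[S^1]$.

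**(D2)** On $K(1)$-local spectra, $X\mapsto X^\vee$ is $p$-adic Anderson duality. Thus there are exact sequences
$$0\to\mathrm{Ext}_{\mathbb Z_p}(\pi_{n-1}X,\mathbb Z_p)\to\pi_{-n}X^\vee\to\mathrm{Hom}_{\mathbb Z_p}(\pi_nX,\mathbb Z_p)\to0 .$$

From now on $\varphi$ is the homomorphism with $\varphi(1+p)=1$.

A pairing $X\otimes X'\to\omega$ is *perfect* if $X\to X'^\vee$ is an equivalence. Every spectrum that we dualize has finitely generated homotopy groups over $\mathbb Z_p$. So this condition is symmetric in $X$ and $X'$, and it can be checked on mod $p$ homotopy groups.

### 2.2. Descent and localization

Over the bases that occur below, $\mathbf K$ satisfies étale hyperdescent, also with coefficients in an algebra ([Tho85], [CM21, Theorem 7.14]). Let $U$ be the spectrum of a ring of $S$-integers, a local field or a finite field, with $p$ invertible on $U$. Then there is a spectral sequence
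$$H^s(U,\mathbb Z_p(t))\Rightarrow\pi_{2t-s}\mathbf K(U).\tag{2.1}$$
It is concentrated in $s\le2$ and degenerates. It is compatible with products and transfers. The image of $\varphi$ in $H^1(U,\mathbb Z_p)$ is its composite with the cyclotomic character. There is a spectral sequence with the same $E_2$-term for any Azumaya algebra over $U$.

Since $R$ is hereditary, localization and dévissage give $\mathbf K(R\text{ on }N)\simeq\mathbf K(R/\mathfrak r_N)$. This spectrum is unchanged if $R$ is replaced by $R\otimes\mathbb Z_N$. It vanishes for $N=p$. Hence $\mathbf K(R)\simeq\mathbf K(R[1/p])$ and $\mathbf K(R\otimes\mathbb Z_p)\simeq\mathbf K(B_{\mathbb Q_p})$.

For torsion-free commutative rings $\Lambda,\Lambda'$, tensor product over $R$ gives pairings
$$\mathbf K(R^\circ\otimes\Lambda)\otimes\mathbf K(R\otimes\Lambda')\to\mathbf K(\Lambda\otimes\Lambda'),\tag{2.2}$$
natural in $\Lambda$ and $\Lambda'$.

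**Lemma 2.1.** *For $N$ prime to $p$, the maps $\mathbf K(R\otimes\mathbb Z_N)\to\mathbf K(R/N)\to\mathbf K(R/\mathfrak r_N)$ are equivalences.*

*Proof.* On $\mathbb Z[1/p]$-algebras, $\mathbf K$ is nil-invariant and satisfies excision [Wei81]. This handles the second map, and reduces the first to the case of a prime $N=\ell$. By Galois descent we may extend scalars to an unramified extension of $\mathbb Z_\ell$ that splits $B$. Choose a maximal order containing the resulting order. The two orders share an ideal of finite index, so by excision it suffices to treat the maximal one. That order is a product of matrix rings over complete discrete valuation rings, and rigidity [Sus84] applies. ∎

**Lemma 2.2.** *Let $\ell\ne p$, and let $s:\mathbf K(\mathbb F_\ell)\to\Sigma^{-1}\omega$ be surjective on $\pi_{-1}$. Then the pairing*
$$\mathbf K(R^\circ\otimes\mathbb Z_\ell)\otimes\mathbf K(R\text{ on }\ell)\to\mathbf K(\mathbb F_\ell)\xrightarrow{s}\Sigma^{-1}\omega$$
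*is perfect. The same holds with $R$ and $R^\circ$ exchanged.*

*Proof.* By Lemma 2.1 and Morita equivalence, this is a sum of pairings for finite fields $k$, each given by the product on $\mathbf K(k)$, the transfer to $\mathbb F_\ell$, and $s$. On mod $p$ homotopy groups such a pairing is the cup product
$$H^i(k,\mu_p^{\otimes t})\times H^{1-i}(k,\mu_p^{\otimes -t})\to H^1(k,\mathbb Z/p)$$
followed by corestriction and $s$. The cup product is perfect, and the other two maps are isomorphisms. ∎

### 2.3. Involutions and relative $K$-theory

We dualize left $R$-modules by $L\mapsto\mathrm{Hom}_{\mathbb Z}(L,\mathbb Z)$ and right modules by $M\mapsto\mathrm{Hom}_R(M,R)$. In both cases we use $*$ to change sides. Both functors preserve projective modules, since every $R$-lattice is projective.

Extending $\Lambda$-linearly, we get involutions on $\mathbf K(R\otimes\Lambda)$ and $\mathbf K(R^\circ\otimes\Lambda)$, natural in $\Lambda$. The pairings (2.2) respect them, because the $\mathbb Z$-dual of $M\otimes_RL$ is the tensor product of the two duals. As $p$ is odd, each spectrum with involution splits functorially as $X^+\oplus X^-$. When $R=\mathbb Z$, the involution acts on $H^s(U,\mathbb Z_p(t))$ by $(-1)^t$.

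For any ring $R'$, define the pushout
$$\mathbf Y_\Lambda(R')=\mathbf K(R'\otimes\mathbb Z_p)\sqcup_{\mathbf K(R')}\mathbf K(R'\otimes\Lambda).$$
Write $\mathbf Y(R')$ for the case $\Lambda=0$, which is the cofibre of $\mathbf K(R')\to\mathbf K(R'\otimes\mathbb Z_p)$. The pairings (2.2) induce pairings
$$\mathbf Y_\Lambda(R^\circ)\otimes\mathbf K(R)\to\mathbf Y_\Lambda(\mathbb Z).\tag{2.3}$$

**Lemma 2.3.** *For both left and right modules, the involution on $\mathbf K(B_{\mathbb R})$ is homotopic to the identity, and the involution on $\mathbf K(B_{\mathbb C})$ is homotopic to $c$. Consequently*
$$\mathbf Y_{\mathbb R}(R^\circ)^-\simeq\mathbf Y(R^\circ)^-,\qquad \mathbf Y_{\mathbb C}(R^\circ)^-\simeq\mathbf Y_{\mathbb R}(R^\circ)^-\oplus\mathbf K(B^\circ_{\mathbb C})^-,$$
*and likewise for $R^\circ[1/N]$.*

*Proof.* By [Sus84] and Galois descent we may use topological $K$-theory. Since $*$ is positive, each module has a contractible space of inner products compatible with $*$. These identify a real module with its dual, and a complex module with its conjugate dual. In particular $\mathbf K(B^\circ_{\mathbb R})^-=0$. Both equivalences follow, because $\mathbf Y$ and $\mathbf Y_{\mathbb C}$ are pushouts of $\mathbf Y_{\mathbb R}$ along maps out of $\mathbf K(B^\circ_{\mathbb R})$. ∎

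## 3. Poitou–Tate duality for hereditary orders

Our goal here is to show that (2.3) is perfect for $\Lambda=0$. The involution $*$ plays no role in this.

We first compute $\pi_0\mathbf Y(\mathbb Z)$. The group $H^2(\mathbb Z[1/p],\mathbb Z_p(1))$ vanishes, and $H^1(\mathbb Z[1/p],\mathbb Z_p)$ injects into $H^1(\mathbb Q_p,\mathbb Z_p)$. So (2.1) gives
$$\pi_0\mathbf K(\mathbb Z)=\mathbb Z_p,\qquad \pi_0\mathbf Y(\mathbb Z)=H^2(\mathbb Q_p,\mathbb Z_p(1))\cong\mathbb Z_p .$$
By local class field theory the latter group is generated by
$$\epsilon=[1+p]\,\varphi,$$
where $[1+p]\in K_1(\mathbb Z_p)$. This class lies in the minus eigenspace.

**Theorem 3.1.** *Let $t:\mathbf Y(\mathbb Z)\to\omega$ be surjective on $\pi_0$. For every hereditary order $R$, the pairing*
$$\mathbf Y(R^\circ)\otimes\mathbf K(R)\to\mathbf Y(\mathbb Z)\xrightarrow{t}\omega$$
*is perfect.*

*Proof.* A hereditary order splits according to the simple factors of $B$ and contains the integers of the centre. So we may assume that $B$ is simple with centre $F$, and $\mathcal O_F\subset R$.

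*Step 1: the case $R=\mathcal O_F$.* Blumberg and Mandell [BM20] construct a map $u:\mathbf Y(\mathbb Z)\to\omega$ with the following property: for every number field $F$, the module structure of $\mathbf Y(\mathcal O_F)$ over $\mathbf K(\mathcal O_F)$, followed by the transfer to $\mathbb Z$ and by $u$, is a perfect pairing. (Their fibre of the completion map is $\Sigma^{-1}\mathbf Y(\mathcal O_F)$, and their trace maps commute with transfers.)

The case $F=\mathbb Q$ shows that $\pi_0\mathbf Y(\mathbb Z)^\vee$ is free on $u$ over $\pi_0\mathbf K(\mathbb Z)=\mathbb Z_p$. Since $t$ is surjective on $\pi_0$, it is a unit multiple of $u$. This proves the theorem for $\mathcal O_F$.

*Step 2: inverting primes.* Let $N$ be prime to $p$. Localization gives $\mathbf Y_{\mathbb Z_N}(R^\circ)\simeq\mathbf Y_{\mathbb Q_N}(R^\circ[1/N])$. Hence there is a pairing
$$\mathbf Y_{\mathbb Z_N}(R^\circ)\otimes\mathbf K(R[\tfrac1N])\to\mathbf Y_{\mathbb Q_N}(\mathbb Z[\tfrac1N])\simeq\mathbf Y_{\mathbb Z_N}(\mathbb Z)\to\mathbf Y(\mathbb Z)\xrightarrow{t}\omega.\tag{3.1}$$
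We claim that (3.1) is perfect if and only if the original pairing is.

The cofibre of $\mathbf Y_{\mathbb Z_N}(R^\circ)\to\mathbf Y(R^\circ)$ is $\Sigma\mathbf K(R^\circ\otimes\mathbb Z_N)$. By naturality of (2.2) in both rings, we get a map of fibre sequences
$$\begin{array}{ccccc}
\mathbf K(R\text{ on }N)&\to&\mathbf K(R)&\to&\mathbf K(R[1/N])\\
\downarrow&&\downarrow&&\downarrow\\
(\Sigma\mathbf K(R^\circ\otimes\mathbb Z_N))^\vee&\to&\mathbf Y(R^\circ)^\vee&\to&\mathbf Y_{\mathbb Z_N}(R^\circ)^\vee .
\end{array}$$
Up to sign, the left vertical map is the sum over $\ell\mid N$ of the pairings of Lemma 2.2. The relevant map $s$ is the desuspension of
$$\Sigma\mathbf K(\mathbb F_\ell)\to\mathbf Y(\mathbb Z)\xrightarrow{t}\omega,$$
where the first arrow is the fibre of $\mathbf Y(\mathbb Z)\to\mathbf Y(\mathbb Z[1/\ell])$.

By the description of the Brauer group, $H^2(\mathbb Z[1/p\ell],\mathbb Z_p(1))$ surjects onto $H^2(\mathbb Q_p,\mathbb Z_p(1))$. So $\epsilon$ dies in $\mathbf Y(\mathbb Z[1/\ell])$, and $s$ is surjective on $\pi_{-1}$. The left vertical map is therefore an equivalence, which proves the claim.

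*Step 3: removing the Brauer class.* Choose $N$ so that $R[1/Np]$ is an Azumaya algebra over $\mathcal O_F[1/Np]$. The descent spectral sequence degenerates, so there is a class $x\in\pi_0\mathbf K(R[1/N])$ whose image over $\overline F$ is the class of the simple module. (Such classes of geometric rank one are also used in [Mat].) Choose $y\in\pi_0\mathbf K(R^\circ[1/N])$ in the same way.

Multiplication by $x$ or $y$ induces an isomorphism of descent spectral sequences, both over $\mathcal O_F[1/Np]$ and over each completion of $F$. We obtain equivalences
$$\mathbf K(\mathcal O_F[\tfrac1N])\simeq\mathbf K(R[\tfrac1N]),\qquad \mathbf Y_{\mathbb Z_N}(\mathcal O_F)\simeq\mathbf Y_{\mathbb Z_N}(R^\circ).$$
They identify the pairing (3.1) for $R$ with that for $\mathcal O_F$, multiplied by $y\otimes_Rx\in\pi_0\mathbf K(\mathcal O_F[1/N])$. This element has rank one, and the kernel of the rank has square zero, so it is a unit. The theorem now follows from Step 1 and from Step 2, applied to both $\mathcal O_F$ and $R$. ∎

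## 4. Symplectic $K$-theory

In this section we describe the spectrum $\mathbf{KSp}(R)$ without its Galois action, and then construct the action.

### 4.1. The Betti and Hodge maps

Let $\mathcal{SP}(R)$ be the groupoid of left $R$-lattices $L$ with a perfect alternating form $\psi:L\times L\to\mathbb Z$ such that $\psi(rx,y)=\psi(x,r^*y)$. Let $\mathrm{KSp}(R)$ be its group completion under orthogonal sum. Define $\mathrm{KSp}(B_{\mathbb R})$ similarly, regarding $B_{\mathbb R}$ as a discrete ring.

Forgetting $\psi$ gives the *Betti map* $c_B:\mathbf{KSp}(R)\to\mathbf K(R)^+$.

The $B_{\mathbb R}$-linear complex structures on $L_{\mathbb R}$ that are polarized by $\psi$ form a contractible space. Indeed, polar decomposition exhibits this space as a retract of the convex set of inner products compatible with $*$. Such a complex structure makes $L_{\mathbb R}$ a $B_{\mathbb C}$-module, so we get a map
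$$\mathrm{KSp}(R)\to\mathrm{KSp}(B_{\mathbb R})\to K^{\mathrm{top}}(B_{\mathbb C}).$$
The *Hodge map* $c_H:\mathbf{KSp}(R)\to\mathbf K(B_{\mathbb C})^-$ is the minus component of its localization.

The next result extends the description of $\mathrm{KSp}(\mathbb Z)$ in [FGV, §3], and the proof follows the same lines.

**Proposition 4.1.** *The map $(c_B,c_H):\mathbf{KSp}(R)\to\mathbf K(R)^+\oplus\mathbf K(B_{\mathbb C})^-$ is an equivalence.*

*Proof.* We use the natural splitting, due to Karoubi [Kar80] and in the present generality to [CDH+, Main Theorem] and [HS, Theorem B]:
$$\mathrm{KSp}(R)[\tfrac12]\simeq K(R)[\tfrac12]^+\oplus\tau_{\ge0}L(R)[\tfrac12].$$
Here $L(R)$ is the $L$-theory of skew-symmetric forms with values in the invertible bimodule $\mathrm{Hom}_{\mathbb Z}(R,\mathbb Z)$. The first summand is included by the hyperbolic map. On it $c_B$ is multiplication by $2$. On it $c_H$ vanishes, because the Hodge module of a hyperbolic form is a complexification. It therefore suffices to show that the induced map
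$$\pi_n(L(R)/p)\to\pi_n(\mathbf K(B_{\mathbb C})^-/p)\tag{4.1}$$
is an isomorphism for $n\ge0$.

Both maps in $L(R)\to L(B)\to L(B_{\mathbb R})$ are equivalences after inverting $2$. For the first, the remaining terms of the localization sequence are sums of modules over the Witt rings $W(\mathbb Z_\ell)$, and these rings are killed by $8$. For the second, the odd $L$-groups vanish, and the even ones are determined up to $2$-primary torsion by signatures at the real places [Sch85, Chapter 10]. So we may replace $R$ by $B_{\mathbb R}$ in (4.1).

Both sides of (4.1) now vanish for $n$ odd. For $n=2i$, the group $L_n(B_{\mathbb R})$ is the Witt group of $(-1)^{i+1}$-Hermitian forms. A complex factor of $B_{\mathbb R}$ contributes one copy of $\mathbb Z/p$ to each side. A real or quaternionic factor contributes one copy to each side if $i$ is odd, and nothing if $i$ is even. So the two sides have the same order.

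Finally, let $W$ be a simple $B_{\mathbb C}$-module. The imaginary part of a compatible Hermitian inner product makes $W$ a symplectic $B_{\mathbb R}$-module whose Hodge module is $W$. The scalars $\mu_p$ act on it and give a map $\Sigma^\infty_+B\mu_p\to\mathrm{KSp}(B_{\mathbb R})$. The $i$-th power of the mod $p$ Bott class of $B\mu_p$ maps to $\beta^i[W]$ in topological $K$-theory [FGV, §2.1]. Hence (4.1) is surjective, and so bijective. ∎

### 4.2. Construction of the Galois action

For a $p$-complete spectrum $X$ and a scheme $S$, put
$$\underline X(S)=\lim_m\ \Gamma\big(S_{\text{ét}},\ \tau_{\le m}(X/p^m)\big).$$
If $S$ is separated and of finite type over $\mathbb C$, Artin's comparison theorem gives $\underline X(S)\simeq X^{S(\mathbb C)}$. So $X\mapsto\underline X$, viewed as a functor to presheaves of spectra on such schemes, has a left adjoint $\mathrm{Re}$, the $p$-completed Betti realization.

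The group $G$ acts on the category of these schemes by changing the structure map to $\mathrm{Spec}\,\mathbb C$. The spectrum $\underline X(S)$ depends only on the underlying scheme, so the adjunction is $G$-equivariant. This has two consequences.

- If $\mathcal X$ is a $G$-equivariant presheaf, then $\mathrm{Re}\,\mathcal X$ is a spectrum with $G$-action.
- Equivariant maps $\mathcal X\to\underline X$ correspond to equivariant maps $\mathrm{Re}\,\mathcal X\to X$.

Take $\mathcal X(S)$ to be the group completion of the groupoid $\mathcal A_R(S)$. It is equivariant because $\mathcal A_R$ is defined over $\mathbb Q$. By uniformization, the orbifold $\mathcal A_R(\mathbb C)$ is the disjoint union, over $(L,\psi)\in\mathcal{SP}(R)$, of the quotients of the contractible spaces of §4.1 by $\mathrm{Aut}(L,\psi)$. So $A\mapsto H_1(A,\mathbb Z)$ identifies its homotopy type with $\mathcal{SP}(R)$, compatibly with sums. Betti realization of presheaves of spaces preserves colimits and finite products, and hence commutes with group completion. Therefore
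$$\mathrm{Re}\,\mathcal X\simeq\mathrm{KSp}(R)^\wedge_p .$$

This defines the Galois action. It is compatible with the usual action on étale homology. The map from the discrete groupoid $\mathcal A_R(\mathrm{Spec}\,\mathbb C)$ is equivariant, so for $R=\mathbb Z$ the action has the property that characterizes it in [FGV, Proposition 6.2].

The torsion subgroup $A[N]$ is a locally constant sheaf of finite projective $R/N$-modules. It gives a map $\mathcal X\to\underline{K(R/N)^\wedge_p}$, and hence the equivariant map
$$\rho:\mathbf{KSp}(R)\to\mathbf K(R/N)$$
used to define $\mathbf{KSp}(R,N)$.

## 5. Atiyah duality for abelian schemes

We now prove the reciprocity law. In this section $p$ is any prime. Schemes are quasi-compact and quasi-separated over $\mathbb Z[1/p]$, with the usual bound on cardinality. We work with hypercomplete sheaves on the big étale site of a scheme $S$, so that all constructions are natural in $S$.

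### 5.1. Lisse spectra

Let $\mathbb S_k=\tau_{\le k}\mathrm{Tot}_k(\mathbb F_p^{\otimes(\bullet+1)})$ be the truncated $k$-th stage of the Adams tower. These form a tower of connective $E_\infty$-rings with limit $\mathbb S_p$. Each has $\pi_0=\mathbb Z/p^{k+1}$, and the sum of its homotopy groups is finite.

A *lisse spectrum* on $S$ is a compatible system of locally constant sheaves of perfect $\mathbb S_k$-modules. We usually suppress $k$ and write $\mathbf 1$ for $\mathbb S_k$. Equivalences can be checked after tensoring with $\mathbb F_p$. We also use the fact that a sheaf with finitely many nonzero homotopy sheaves, all locally constant and finite, is locally constant.

The map from $\mathrm{pic}(\mathbb S_p)$ to the tower $\{\mathrm{pic}(\mathbb S_k)\}$ becomes a pro-equivalence after applying $\tau_{\le m}(-/p^m)$; this is clear on homotopy groups. So there is a natural map from the Picard spectrum of lisse spectra on $S$ to $\underline P(S)$.

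For a pointed sheaf of spaces $Y$ over $S$, let $\mathcal C(Y)=\mathcal Hom(\Sigma^\infty Y,\mathbf 1)$. This functor is lax symmetric monoidal for the smash product. We apply it to three families, each closed under products.

(a) $Y=A_+$, for an abelian scheme $A$.

(b) $Y=X/(X-e)$, for a smooth separated $S$-scheme $X$ with a section $e$.

(c) $Y=BT_+$, for a lisse sheaf $T$ of finite free $\mathbb Z_p$-modules. Here we set $\mathcal C(BT_+)=\mathrm{colim}_n\,\mathcal C(B(T/p^n)_+)$.

**Lemma 5.1.** *In each case $\mathcal C(Y)$ is a lisse spectrum, and the Künneth maps are equivalences. In case (b), $\mathcal C(Y)$ is invertible.*

*Proof.* With coefficients $\mathbb F_p$, the cohomology sheaves are locally constant, finite, and zero in large degrees. This is smooth and proper base change in case (a), and relative purity in case (b). In case (c) they are the exterior powers of the dual of $T/p$. By dévissage, the cochains $\mathcal C(Y;M)$ are locally constant for every $\mathbb S_k$-module $M$ with finite total homotopy.

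The map $\mathcal C(Y)\otimes M\to\mathcal C(Y;M)$ is an equivalence when $M$ is perfect. It is then an equivalence for every $M$ as above, because $M$ receives arbitrarily highly connected maps from perfect modules, and both sides lower connectivity by a bounded amount.

The case $M=\mathbb S_{k-1}$ gives compatibility in $k$. The case $M=\mathbb F_p$ shows that $\mathcal C(Y)$ is perfect, and reduces the remaining assertions to their standard versions modulo $p$. ∎

In case (b) put $\mathcal E(X)=\mathcal C(X/(X-e))$. For a vector bundle $\mathcal V$ with its zero section, define
$$\mathrm{Th}(\mathcal V)=\mathcal E(\mathcal V)^{-1}.$$

Now let $Y$ be $A$ or $BT$, and let $h(Y)$ be the dual of $\mathcal C(Y_+)$. The group law makes $h(Y)$ an augmented commutative algebra, and $\mathcal C(Y_+)$ is the dual module. Put
$$\mathcal D(Y)=\mathcal C(Y_+)\otimes_{h(Y)}\mathbf 1 .$$
This construction is symmetric monoidal in $Y$, and so is the natural map $\mathcal C(Y_+)\to\mathcal D(Y)$.

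**Lemma 5.2.** *The object $\mathcal D(Y)$ is an invertible lisse spectrum. Modulo $p$, the map $\mathcal C(Y_+)\to\mathcal D(Y)$ is an isomorphism on the top cohomology sheaf of $Y$.*

*Proof.* Each homotopy sheaf of $\mathcal D(Y)$ is computed by a finite skeleton of the bar construction, so it is locally constant and finite. On a stalk, the mod $p$ homology of $Y$ is an exterior algebra on $d$ generators of degree one, for some $d$. The cohomology is a free module over it on the top class. So the stalk of $\mathcal D(Y)\otimes\mathbb F_p$ is $\Sigma^{-d}\mathbb F_p$, generated by that class. It follows that the stalk of $\mathcal D(Y)$ is $\Sigma^{-d}\mathbf 1$. ∎

We define
$$J(T)=\mathcal D(BT)^{-1}.$$
By Lemma 5.2, an automorphism $u$ of $T=\mathbb Z_p$ acts on $J(T)$ with degree $u$.

### 5.2. The reciprocity law

**Theorem 5.3.** *There is a homotopy*
$$\theta_A:\ J(T_pA)\simeq\mathrm{Th}(\mathrm{Lie}\,A)$$
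*between symmetric monoidal functors from the groupoid of abelian schemes over $S$ to $\Omega^\infty\underline P(S)$. It is natural for all morphisms of schemes.*

*Proof.* We compose three equivalences, each of them natural and symmetric monoidal.

(i) The Kummer sequences give compatible homomorphisms $A\to B(A[p^n])$. These induce a map $h(A)\to h(BT_pA)$ of augmented algebras. It is an equivalence, because the mod $p$ cohomology of an abelian variety is the exterior algebra on the dual of $A[p]$. Hence $\mathcal D(BT_pA)\simeq\mathcal D(A)$.

(ii) The collapse map $A_+\to A/(A-e)$ gives a composite
$$\mathcal E(A)\to\mathcal C(A_+)\to\mathcal D(A).$$
The class of a point generates the top cohomology of an abelian variety. So this composite is an equivalence by Lemma 5.2.

(iii) Let $\widetilde A\to S\times\mathbb A^1$ be the deformation to the normal cone of the zero section. It is a smooth separated scheme with a section, with fibre $\mathrm{Lie}\,A$ at $0$ and fibre $A$ at $1$. Its formation commutes with base change and products. Étale cohomology with $p$-power torsion coefficients is homotopy invariant, so $\underline P(S)\simeq\underline P(S\times\mathbb A^1)$. The invertible object $\mathcal E(\widetilde A)$ therefore gives a homotopy $\mathcal E(\mathrm{Lie}\,A)\simeq\mathcal E(A)$ in $\underline P(S)$.

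Together these give $\mathcal E(\mathrm{Lie}\,A)\simeq\mathcal D(BT_pA)$. Passing to inverses gives $\theta_A$. ∎

### 5.3. Comparison with topology

The same construction applies to the real torus $L_{\mathbb R}/L$ of a lattice $L$, with singular cochains in place of étale ones. In step (iii) we use instead the covering map $L_{\mathbb R}\to L_{\mathbb R}/L$, which is a homeomorphism near the origin. The result is a symmetric monoidal equivalence
$$\theta^{\mathrm{top}}_L:\ J(L\otimes\mathbb Z_p)\simeq S^{L_{\mathbb R}} .$$
This is a form of Clausen's product formula [Cl17, Theorem 1.1]. It defines a map
$$j:\mathbf Y_{\mathbb R}(\mathbb Z)\to\omega .$$

**Lemma 5.4.** *Let $S$ be separated and of finite type over $\mathbb C$. Under $\underline P(S)\simeq P^{S(\mathbb C)}$, the homotopy $\theta_A$ is $\theta^{\mathrm{top}}$ applied to the local system $H_1(A/S,\mathbb Z)$. The identification is natural in $S$ and symmetric monoidal.*

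*Proof.* Analytification is a morphism of topoi. It gives lax monoidal comparison maps from each $\mathcal C(Y)$ to the fibrewise cochains of $Y(\mathbb C)$. These maps are equivalences by Artin's theorem, and they identify steps (i) and (ii) with their topological versions.

For step (iii), restrict to the interval $[0,1]\subset\mathbb A^1(\mathbb C)$. The map $(v,t)\mapsto\exp(tv)$ lifts to a family of homomorphisms $\mathrm{Lie}\,A\times[0,1]\to\widetilde A(\mathbb C)$. This family is a local homeomorphism along the zero section. It is the identity at $t=0$ and the exponential map at $t=1$, and it commutes with products. So it trivializes $\mathcal E(\widetilde A)$ over the interval, and identifies step (iii) with the equivalence induced by the exponential map. ∎

### 5.4. Isogenies

Let $\Gamma$ be a locally constant sheaf of finite abelian groups of order prime to $p$. There are two maps
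$$\eta,\delta:\ \mathbf 1\to\mathcal C(\Gamma_+)\to\mathcal C(\Gamma_+)_{h\Gamma},$$
given by the constant function and by the delta function at the origin. The map $\delta$ is an equivalence. We put $|\Gamma|=\delta^{-1}\eta$. On stalks this is multiplication by the order of $\Gamma$, so it is an automorphism of $\mathbf 1$.

The construction $\Gamma\mapsto|\Gamma|$ is symmetric monoidal. It is pulled back from the same construction for finite groups over a point. For $\ell\ne p$ it thus defines a map
$$\mathrm{card}:K(\mathbb F_\ell)\to\Sigma^{-1}P,\qquad 1\mapsto[\ell].$$
This is the tame $J$-homomorphism of [Cl11].

Let $f:A\to A'$ be an étale isogeny of degree prime to $p$, with kernel $\Gamma$. It induces isomorphisms on $T_p$ and on $\mathrm{Lie}$. So $\theta_A$ and $\theta_{A'}$ differ by a loop in $\Omega^\infty\underline P(S)$.

**Lemma 5.5.** *This loop is $|\Gamma|^{\pm1}$, with a sign independent of $f$. The identification is natural in $S$ and symmetric monoidal in $f$.*

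*Proof.* By étale excision, $f$ induces an equivalence $\mathcal E(A')\simeq\mathcal E(A)$. Applying the same fact to $\widetilde A\to\widetilde A'$ shows that, under step (iii), this is the equivalence induced by $\mathrm{Lie}\,f$. Under step (i), $T_pf$ induces the equivalence $\mathcal D(A')\simeq\mathcal D(A)$ given by pullback along $f$. It remains to compare the two versions of step (ii).

Translation gives a $\Gamma$-equivariant equivalence $\Gamma_+\wedge A/(A-e)\simeq A/(A-\Gamma)$. Consider the map
$$\mathcal C(\Gamma_+)\otimes\mathcal E(A)\simeq\mathcal C(A/(A-\Gamma))\to\mathcal C(A_+)\to\mathcal D(A).$$
It factors through the homotopy orbits of $\Gamma$, because $\Gamma$ acts on $\mathcal C(A_+)$ through $h(A)$. Restricting it along the delta function gives step (ii) for $A$. Restricting it along the constant function gives step (ii) for $A'$, pulled back along $f$. So the two differ by $\delta^{-1}\eta$. Every map used here is natural in $S$ and compatible with products of isogenies. ∎

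## 6. The main theorem and its proof

From now on $p$ is odd again.

**Theorem 6.1.** *For every $N$ prime to $p$ there is a $G$-equivariant equivalence*
$$\mathbf{KSp}(R,N)\simeq\big(\mathbf Y_{\mathbb C}(R^\circ[1/N])^-\big)^\vee .$$

We construct the map in §6.1, treat $N=1$ in §6.2, and add the level in §6.3.

### 6.1. The pairing

Let $S$ be a complex scheme as in §4.2, and let $A\in\mathcal A_R(S)$. To a finitely generated projective right module $M$ we attach a point of $\Omega^\infty\underline P(S)$, as follows.

- If $M$ is a module over $R\otimes\mathbb Z_p$, take $J(M\otimes_{R\otimes\mathbb Z_p}T_pA)$.
- If $M$ is a module over $B_{\mathbb C}$, take $\mathrm{Th}(M\otimes_{B_{\mathbb C}}\mathrm{Lie}\,A)$.

If $M$ is a module over $R$, Serre's tensor construction gives an abelian scheme $M\otimes_RA$. Its Tate module is $M\otimes_RT_pA$, and its Lie algebra is $M\otimes_R\mathrm{Lie}\,A$. So $\theta_{M\otimes_RA}$ is a homotopy between the points attached to $M\otimes\mathbb Z_p$ and $M\otimes\mathbb C$.

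All of these constructions are coherently additive in $M$ and in $A$, since the tensor functors are biadditive and $J$, $\mathrm{Th}$ and $\theta$ are symmetric monoidal. After group completion they define a map of presheaves
$$\big(K(R^\circ\otimes\mathbb Z_p)\sqcup_{K(R^\circ)}K(B^\circ_{\mathbb C})\big)\otimes\mathcal X\to\underline P .$$

This map is $G$-equivariant. Indeed, the structure map of $S$ enters only through the equivariant functor that sends a $B_{\mathbb C}$-module to a $B\otimes\mathcal O_S$-module. Everything else depends only on the underlying scheme. By §4.2 we obtain an equivariant pairing
$$\mathbf Y_{\mathbb C}(R^\circ)\otimes\mathbf{KSp}(R)\to\omega,\tag{6.1}$$
with trivial action on $\omega$. The involution commutes with $G$, so (6.1) gives an equivariant map
$$\Phi:\mathbf{KSp}(R)\to\big(\mathbf Y_{\mathbb C}(R^\circ)^-\big)^\vee .$$

### 6.2. Proof for $N=1$

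To show that $\Phi$ is an equivalence we may forget the action. By Lemma 2.3, its target is then
$$(\mathbf Y_{\mathbb R}(R^\circ)^-)^\vee\oplus(\mathbf K(B^\circ_{\mathbb C})^-)^\vee .$$
We show that the two components of $\Phi$ are $c_B$ and $c_H$, each followed by an equivalence. Proposition 4.1 then finishes the proof.

*The first component.* The exponential map identifies the real bundle underlying $\mathrm{Lie}\,A$ with $H_1(A,\mathbb R)$. By Lemma 5.4, the restriction of (6.1) to $\mathbf Y_{\mathbb R}(R^\circ)$ is therefore the composite
$$\mathbf Y_{\mathbb R}(R^\circ)\otimes\mathbf{KSp}(R)\xrightarrow{1\otimes c_B}\mathbf Y_{\mathbb R}(R^\circ)\otimes\mathbf K(R)^+\to\mathbf Y_{\mathbb R}(\mathbb Z)\xrightarrow{j}\omega .$$
The minus part of $\mathbf Y_{\mathbb R}(R^\circ)$ lands in $\mathbf Y_{\mathbb R}(\mathbb Z)^-\simeq\mathbf Y(\mathbb Z)^-$.

Let $t:\mathbf Y(\mathbb Z)\to\omega$ be the map that equals $j$ on the minus part and vanishes on the plus part. The map $J$ sends $[1+p]\in K_1(\mathbb Z_p)$ to $[1+p]\in\pi_1\omega$. So (D1) gives
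$$t(\epsilon)=[1+p]\,\varphi=2[S^1].$$
This is a generator, so Theorem 3.1 applies to $t$.

Since $t$ vanishes on the plus part, eigenspectra of the same sign are orthogonal. Hence $\mathbf Y(R^\circ)^-\otimes\mathbf K(R)^+\to\omega$ is perfect, as required.

*The second component.* The restriction of (6.1) to $\mathbf K(B^\circ_{\mathbb C})$ depends only on the topological $B_{\mathbb C}$-bundle $\mathrm{Lie}\,A$. It is induced by
$$\mathbf K(B^\circ_{\mathbb C})\otimes\mathbf K(B_{\mathbb C})\to KU_p\xrightarrow{\mathrm{Th}}\omega .$$
The map $\mathrm{Th}$ sends $1$ to $[S^2]$, which generates $\pi_0\omega$. By (D2) and Bott periodicity, it makes the product on $KU_p$ a perfect pairing. Since $B_{\mathbb C}$ is a product of matrix algebras, the displayed pairing is perfect too.

By (D2) we have $\pi_0\big((KU_p^-)^\vee\big)=0$. So $\mathrm{Th}$ vanishes on $KU_p^-$, and eigenspectra of $c$ of opposite signs are orthogonal. Hence $\mathbf K(B^\circ_{\mathbb C})^-\otimes\mathbf K(B_{\mathbb C})^-\to\omega$ is perfect, and the second component is $c_H$ followed by an equivalence. ∎

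### 6.3. Proof for general $N$

Put $\mathbf F=\mathbf K(R^\circ\text{ on }N)$, with the involution that it has as a fibre and with trivial $G$-action. There is an equivariant cofibre sequence
$$\Sigma\mathbf F\to\mathbf Y_{\mathbb C}(R^\circ)\to\mathbf Y_{\mathbb C}(R^\circ[1/N]).\tag{6.2}$$
Let $\kappa:\mathbf K(R/N)\to(\Sigma\mathbf F)^\vee$ be adjoint to the pairing
$$\mathbf F\otimes\mathbf K(R/N)\to\bigoplus_{\ell\mid N}\mathbf K(\mathbb F_\ell)\xrightarrow{\mathrm{card}}\Sigma^{-1}\omega .$$

**Lemma 6.2.** *The map $\kappa$ is an equivalence. It carries $\mathbf K(R/N)^\pm$ to $(\Sigma\mathbf F^\mp)^\vee$.*

*Proof.* The image of $\varphi$ in $\pi_{-1}\mathbf K(\mathbb F_\ell)=H^1(\mathbb F_\ell,\mathbb Z_p)$ is $\varphi(\ell)$ times a generator, and $\varphi(\ell)\ne0$. The map $\mathrm{card}$ sends this image to $[\ell]\varphi=2\varphi(\ell)[S^1]$. So $\mathrm{card}$ is an isomorphism on $\pi_{-1}$, and $\kappa$ is an equivalence by Lemmas 2.1 and 2.2.

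The derived $\mathbb Z$-dual of $\mathbb F_\ell$ is $\mathbb F_\ell[-1]$. So the involution of $\mathbf K(\mathbb Z\text{ on }\ell)$ negates the class of $\mathbb F_\ell$, and hence negates all of $\pi_{-1}$. Since $\pi_{-2}=0$, fact (D2) shows that $\mathrm{card}$ vanishes on the plus part. This gives the assertion about signs. ∎

**Lemma 6.3.** *The map $\mathbf{KSp}(R)\to(\Sigma\mathbf F)^\vee$ obtained from (6.1) and (6.2) is equivariantly homotopic to $\pm\kappa\circ\rho$.*

*Proof.* Let $\mathcal M$ be the additive category of inclusions $M\subset M'$ of right $R$-lattices with $M'\mathfrak r_N\subset M$. Taking the cokernel defines a map $K(\mathcal M)\to K(R^\circ\text{ on }N)$.

This map has a section. Indeed, $\mathcal M$ is the category of finitely generated projective right modules over the hereditary order
$$\begin{pmatrix}R&R\\ \mathfrak r_N&R\end{pmatrix}.$$
Any $R/\mathfrak r_N$-module $\overline M$ defines a module $(0\to\overline M)$ over this order, with cone $\overline M$. The resolution theorem turns this exact functor into the required section.

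It therefore suffices to compare the two pairings on $K(\mathcal M)$. An object $M\subset M'$ gives the loop in $\mathbf Y_{\mathbb C}(R^\circ)$ determined by the isomorphisms $M\otimes\mathbb Z_p\cong M'\otimes\mathbb Z_p$ and $M\otimes\mathbb C\cong M'\otimes\mathbb C$. By construction, its pairing with $A$ is the loop of Lemma 5.5 for the isogeny $M\otimes_RA\to M'\otimes_RA$. The kernel of this isogeny is $(M'/M)\otimes_RA[N]$. So the pairing is
$$\big|(M'/M)\otimes_RA[N]\big|^{\pm1}.$$
This identification is additive in both variables and natural in the underlying scheme $S$. It is therefore the required equivariant homotopy. ∎

*End of the proof of Theorem 6.1.* The two lemmas give a commutative square of spectra with $G$-action
$$\begin{array}{ccc}
\mathbf{KSp}(R)&\longrightarrow&\mathbf K(R/N)^+\\
{\scriptstyle\Phi}\downarrow&&\downarrow{\scriptstyle\pm\kappa}\\
(\mathbf Y_{\mathbb C}(R^\circ)^-)^\vee&\longrightarrow&(\Sigma\mathbf F^-)^\vee .
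\end{array}$$
Both vertical maps are equivalences. The fibre of the top row is $\mathbf{KSp}(R,N)$. By (6.2), the fibre of the bottom row is $(\mathbf Y_{\mathbb C}(R^\circ[1/N])^-)^\vee$. ∎

## 7. Consequences in homotopy and homology

Write $\mathbf Y_\Lambda$ for $\mathbf Y_\Lambda(R^\circ[1/N])$. Everything in this section is read off from the equivariant cofibre sequence
$$\mathbf K(B^\circ_{\mathbb C})^-\to\mathbf Y_{\mathbb C}^-\to\mathbf Y^-,\tag{7.1}$$
in which $G$ acts trivially on the last term. By §6.2, the dual of the first map is the Hodge map. The spectrum $\mathbf Y^-_{\mathbb R}$ gives a splitting that is equivariant for $c$.

### 7.1. The action on homotopy groups

Let $q$ be a power of $p$. By Theorem 6.1 and (D2), the group $\pi_m(\mathbf{KSp}(R,N)/q)$ is Pontryagin dual to $\pi_{-m}(\mathbf Y^-_{\mathbb C}/q)$. For $m=2i$ put
$$V=\pi_{-2i}(\mathbf K(B^\circ_{\mathbb C})^-/q)=\big(K_0(B^\circ_{\mathbb C})\otimes\mu_q^{\otimes -i}\big)^{c=-1},\qquad W=\pi_{-2i}(\mathbf Y^-/q).$$
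The boundary map and the edge map of Galois descent give a homomorphism
$$W\to\pi_{-2i-1}\big(\mathbf K(R^\circ[1/N])^-/q\big)\to H^1(\mathbb Q,V).\tag{7.2}$$
Since $c$ acts on $V$ by $-1$, each class in $H^1(\mathbb Q,V)$ contains a unique cocycle that vanishes at $c$. For $y\in W$, let $z_y$ be this cocycle for the image of $y$.

**Theorem 7.1.** *The action of $G$ on $\pi_m(\mathbf{KSp}(R,N)/q)$ is trivial for $m$ odd. For $m=2i$ there is an exact sequence of $G$-modules*
$$0\to\mathrm{Hom}(W,\mathbb Z/q)\to\pi_{2i}(\mathbf{KSp}(R,N)/q)\xrightarrow{c_H}\mathrm{Hom}(V,\mathbb Z/q)\to0$$
*with trivial action on the kernel. Let $\tilde y$ be the lift of $y\in W$ given by $\mathbf Y^-_{\mathbb R}$. Then, for a suitable choice of sign in (7.2),*
$$\langle\sigma x-x,\ \tilde y\rangle=\langle c_H(x),\ z_y(\sigma^{-1})\rangle\qquad(\sigma\in G).$$

*Proof.* The spectrum $\mathbf K(B^\circ_{\mathbb C})/q$ has homotopy only in even degrees, and (7.1) splits. This gives the assertion for $m$ odd and the exact sequence.

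The lifts of $y$ to $\pi_{-2i}(\mathbf Y^-_{\mathbb C}/q)$ form a $V$-torsor with $G$-action. By the definition of $\mathbf Y_{\mathbb C}$ as a pushout, this is the torsor of nullhomotopies, in $\mathbf K(B^\circ_{\mathbb C})^-/q$, of the boundary of $y$. We may replace $\mathbb C$ by $\overline{\mathbb Q}$ here, by rigidity. The class of this torsor is then, by definition, the value of the edge map.

Since $c$ fixes $\tilde y$, we conclude that $\sigma\tilde y-\tilde y=z_y(\sigma)$. The formula follows from $\langle\sigma x,\tilde y\rangle=\langle x,\sigma^{-1}\tilde y\rangle$. ∎

**Example 7.2.** Take $R=\mathbb Z$ and $i=2k-1$. By (2.1), the map (7.2) identifies $W$ with
$$\ker\big(H^1(\mathbb Z[1/Np],\mu_q^{\otimes -i})\to H^1(\mathbb Q_p,\mu_q^{\otimes -i})\big).$$
Up to a unit, pushing out the extension of Theorem 7.1 along $y$ gives the extension with class $z_y$. So $\pi_{4k-2}(\mathbf{KSp}(\mathbb Z,N)/q)$ is the universal extension of $\mu_q^{\otimes(2k-1)}$ by a trivial $\mathbb Z/q$-module that is unramified outside $Np$ and split at $p$. For $N=1$ this is the main theorem of [FGV], in the form given in their §7.5.

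**Example 7.3.** Take $R=\mathcal O_E$ for a CM field $E$, with $N=1$ and $i=0$. By Shapiro's lemma, $z_y$ corresponds to a character $\chi:\mathrm{Gal}(\overline{\mathbb Q}/E)\to\mathbb Z/q$ on which $c$ acts by $-1$. Extend each embedding $\tau$ of $E$ to an automorphism $w_\tau$ of $\overline{\mathbb Q}$, in such a way that $w_{c\tau}=cw_\tau$.

Let $x$ be the class of an abelian variety with CM type $\Psi$. The explicit form of Shapiro's isomorphism shows that the right side of the formula is a unit multiple of
$$\chi\Big(\prod_{\tau\in\Psi}w_{\sigma\tau}^{-1}\,\sigma\,w_\tau\Big).$$
The product is Tate's half-transfer, which occurs in the main theorem of complex multiplication [Mil07, §4]. In [FGV] this expression is an input to the proof. Here it is the degree zero term of the answer.

### 7.2. The action on stable homology

**Proposition 7.4.** *Let $\iota:\mathbb Q_p\to\mathbb C$ be an embedding. As a spectrum with action of $\mathrm{Aut}(\mathbb C/\iota\mathbb Q_p)$, the spectrum $\mathbf{KSp}(R,N)$ is the sum of $\mathbf K(B_{\mathbb C})^-$ and a spectrum with trivial action. The projection to the first summand is the Hodge map.*

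*Proof.* The embedding gives a ring map $R^\circ\otimes\mathbb Z_p\to B^\circ_{\mathbb C}$ under $R^\circ[1/N]$. This defines a retraction $\mathbf Y_{\mathbb C}\to\mathbf K(B^\circ_{\mathbb C})$, which commutes with the involution and with $\mathrm{Aut}(\mathbb C/\iota\mathbb Q_p)$. So (7.1) splits equivariantly for this group. Now dualize. ∎

Let $F_\infty\subset\mathbb C$ be the field generated by $\mu_{p^\infty}$ and all conjugates of the centres of the simple factors of $B$.

**Corollary 7.5.** *Suppose $p$ does not divide the Schur index of any simple factor of $B$.*

*(i) The space $\Omega_0^\infty\mathrm{KSp}(R)^\wedge_p$ is equivariantly a covering space of $\Omega_0^\infty\big((\mathbf Y_{\mathbb C}(R^\circ)^-)^\vee\big)$.*

*(ii) The action of $\mathrm{Aut}(\mathbb C/F_\infty)$ on the stable homology $H_*(\Omega^\infty_0\mathrm{KSp}(R);\mathbb Z/q)$ factors through the Galois group of the maximal abelian extension of $F_\infty$ in which every prime above $p$ splits completely.*

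*Proof.* (i) By the hypothesis, $K(B)$ agrees $p$-locally with the $K$-theory of the centre. For number fields and finite fields the Quillen–Lichtenbaum theorem holds [CM21, Theorem 7.13]. With the localization sequence, it shows that $K(R)^\wedge_p\to\mathbf K(R)$ is bijective on $\pi_n$ for $n\ge2$ and injective on $\pi_1$. The same holds for the $L$-theory summand of $\mathrm{KSp}(R)$, because (4.1) is an isomorphism. Now apply Theorem 6.1.

(ii) Suppose $\sigma$ fixes $F_\infty$. Then it acts trivially on the homotopy groups of $\mathbf K(B^\circ_{\mathbb C})$. Endomorphisms of $KU_p$ are determined by their effect on homotopy groups, so $\sigma$ acts on this spectrum by the identity in the homotopy category.

By (7.1), $\sigma$ therefore acts on $\mathbf Y^-_{\mathbb C}$ by $1+a(\sigma)$, for a map $a(\sigma):\mathbf Y^-\to\mathbf K(B^\circ_{\mathbb C})^-$. The function $a$ is a homomorphism to an abelian group. By Proposition 7.4, it vanishes on every $\sigma$ that also fixes a copy of $\mathbb Q_p$. By (i), any $\sigma$ with $a(\sigma)=0$ acts trivially on the stable homology.

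Finally, the group completion theorem shows that each stable homology class comes from a component of $\mathcal A_R$ defined over a number field. So the action factors through a continuous action of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Every element of a decomposition group above $p$ extends to an automorphism of $\mathbb C$ that fixes a copy of $\mathbb Q_p$. Hence the kernel of the action of $\mathrm{Gal}(\overline{\mathbb Q}/F_\infty)$ is closed, and contains all commutators and all decomposition groups above $p$. ∎
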